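\documentclass{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{defn*}{Definition}
\newtheorem*{rems*}{Remarks}
\newtheorem*{ex*}{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\hyp}{\mathbb H}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\Index}{\operatorname{index}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\spec}{\operatorname{spec}}

\begin{document}

\title[Hall plateaus and extended states on the hyperbolic plane]
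{Quantum Hall effect on the hyperbolic plane: plateaus and extended states}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the discrete model of the quantum Hall effect on the hyperbolic plane,
with an independent random potential of bounded density and arbitrary strength.
Carey, Hannabuss and Mathai proved that the Hall conductance is quantised
provided the Fermi projection is sufficiently regular. We prove that it is
quantised and constant on {\em every} interval free of absolutely continuous
spectrum, and that singular continuous spectrum never occurs. When the density
is positive on an interval and zero elsewhere, we show that the extended
energies form an open set, and that two different plateaus are always separated
by an interval of purely absolutely continuous spectrum.
\end{abstract}

\maketitle

\section*{Introduction}

Carey, Hannabuss, Mathai and McCann \cite{CHMM} introduced a model of the
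quantum Hall effect in which the sample is the hyperbolic plane and the crystal
is an orbit of the fundamental group $\Gamma$ of a closed surface of genus
$g\ge2$. They proved that the Hall conductance $\sigma_E$ is quantised when the
Fermi level $E$ lies in a spectral gap. Carey, Hannabuss and Mathai \cite{CHM}
added disorder. Their main result, \cite[Theorem 4.6]{CHM}, states that
$\sigma_E\in2(g-1)\Z$ in a {\em gap in extended states}. That term has a
technical meaning there. The Fermi projection is assumed to satisfy a
Hilbert--Schmidt condition and a Sobolev condition, and a gap is by definition a
maximal interval on which $\sigma_E$ is constant. The spectral type of the
Hamiltonian plays no part. The extensions to orbifolds \cite{MM} and to samples
with boundary \cite{MT} concern spectral gaps.

In this paper we prove, for independent disorder, that the term can be taken
literally. Our results go in three directions.
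\begin{enumerate}
\item On any open interval without absolutely continuous spectrum, the spectrum
is pure point and $\sigma_E$ is a constant in $2(g-1)\Z$. No localisation
estimate and no regularity of the Fermi projection is assumed (Theorem
\ref{plateau}).
\item If the single-site density is positive on an interval and zero elsewhere,
the extended energies form an {\em open} set $\cE$. Apart from finitely many
band edges, $\sigma_E$ is defined and locally constant on the whole complement
of $\cE$, mobility edges included. Hence different plateaus are separated by an
interval of purely absolutely continuous spectrum (Theorem \ref{main}).
\item This range of energies is optimal up to a null set: at almost every point
of $\cE$, the summability condition under which $\sigma_E$ is defined fails
(Proposition \ref{sharp}).
\end{enumerate}

In the Euclidean plane, plateaus are derived from quantitative localisation
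hypotheses \cite{BES,AG}. A change of the conductance is known to force
dynamical delocalisation at some energy \cite{GKS,PRR}, and a nonzero
conductance forces absolutely continuous {\em edge} spectrum \cite{BY}. The
Euclidean bulk spectrum is expected to be pure point, with the conductance
jumping at isolated energies, so we do not expect (1) or (2) to hold there.
Absolutely continuous bulk spectrum was obtained on trees by Klein \cite{Kl} and
by Aizenman and Warzel \cite{AW}. Becker and Oltman \cite{BO} recently obtained
it on the hyperbolic square lattice, on a set of positive measure for
sufficiently weak disorder, and on intervals for distributions close to a Cauchy
law. These works verify quantitative criteria, whereas here the extended states
are forced by an index. As far as we know, the absence of singular continuous
spectrum and the openness of $\cE$ at arbitrary disorder are new even without a
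magnetic field.

Section 1 describes the model. In Section 2 we prove the index formula under the
Hilbert--Schmidt condition alone, following Connes \cite{Co} and Avron, Seiler
and Simon \cite{ASS}. We then bound the Hilbert--Schmidt norm in terms of the
imaginary part of the Green function. Section 3 contains the main idea. By
non-amenability, a column of the resolvent puts appreciable mass in every
direction. By hyperbolicity, a given measure can look like this from only a few
sites. The two facts are compatible on the singular spectrum only if the
spectral measure consists of large atoms. This is modelled on the counting of
trifurcations by mass transport in percolation theory \cite{BLPS,Hu}, and (2) is
a quantum analogue of the inequality $p_c<p_u$ of Benjamini and Schramm
\cite{BS}. The main theorem is proved in the last section, which ends with an
example and a statement of what remains open.

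\section{The discrete model}

\subsection{The Hamiltonian}

Let $\hyp$ be the unit disc with the metric $d$ of curvature $-1$, and let
$\Gamma$ act on it as the covering group of a closed oriented surface of genus
$g\ge2$. Let $X\subset\hyp\setminus\{0\}$ be a union of finitely many orbits,
and let $X_0$ contain one point of each. The magnetic field is encoded in a
projective unitary representation of $\Gamma$ on $\ell^2(X)$ of the form
$U(\gamma)\delta_x=e^{i\vartheta(\gamma,x)}\delta_{\gamma x}$.

Let $H_0$ be a self-adjoint operator which commutes with $U$ and has finite
range, so that $H_0(x,y)=0$ when $d(x,y)$ is large. We assume that the graph
whose edges are the pairs $x\neq y$ with $H_0(x,y)\ne0$ is connected. Its graph
distance is then comparable to $d$. This covers the Harper operator of
\cite{CHM} for every flux. After passing to a torsion-free subgroup of the
symmetry group, it also covers all regular hyperbolic lattices. The random
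Hamiltonian is
$$H=H_0+V,$$
where the $V_x$, $x\in X$, are independent with a common density $\rho$. We
consider two conditions.
\begin{itemize}
\item[(D1)] $\rho$ is bounded, and $\int|v|^{s_0}\rho(v)\,dv<\infty$ for some
$s_0>0$.
\item[(D2)] $\rho$ vanishes outside an open interval $(a,b)$, possibly
unbounded, and has a positive lower bound on each compact subset of $(a,b)$.
\end{itemize}
Condition (D1) is assumed throughout, and (D2) only where stated. The uniform,
Gaussian and Cauchy laws satisfy both. The disorder space is $\Omega=\R^X$ with
the product measure $\PP$, on which $\Gamma$ acts ergodically. A random operator
is {\em covariant} if $U(\gamma)A_\omega U(\gamma)^*=A_{\gamma\omega}$.

We write $z=E+i\eta$, $G=G(z)=(H-z)^{-1}$ and $P_E=1_{(-\infty,E]}(H)$. The
spectral measure of $\delta_x$ is $\mu_x$, and $\mu_x^s$ is its singular part.
The letters $C,c,\alpha,\beta$ denote positive constants which may change from
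line to line.

\subsection{Three standard tools}

The first is the {\em mass transport principle}: if
$m:X\times X\to[0,\infty]$ satisfies $m(\gamma x,\gamma y)=m(x,y)$, then
\begin{equation}\label{mtp}
\sum_{x\in X_0}\sum_{y\in X}m(x,y)=\sum_{x\in X_0}\sum_{y\in X}m(y,x).
\end{equation}

The second is the {\em Schur complement formula}. Put $u_x(z)=G\delta_x/G(x,x)$,
and let $G^x$ be the resolvent with the site $x$ deleted, extended by zero. Then
\begin{equation}\label{schur}
G(x,x)=\frac1{V_x-\Sigma_x},\qquad
G=G^x+\frac{|u_x(z)\rangle\langle u_x(\bar z)|}{V_x-\Sigma_x},
\end{equation}
where $\Sigma_x$, $u_x$ and $G^x$ do not depend on $V_x$. For $\eta>0$,
\begin{equation}\label{ward}
\eta\|G\delta_x\|^2=\im G(x,x),\qquad
\eta\|u_x(z)\|^2=\eta\|u_x(\bar z)\|^2=\im\Sigma_x .
\end{equation}

The third is {\em spectral averaging} \cite{SW}: if a measurable random set
$I_\omega\subset\R$ does not depend on $V_x$, then
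\begin{equation}\label{avg}
\E\,\mu_x(I_\omega)\le\|\rho\|_\infty\,\E\,|I_\omega| .
\end{equation}
In particular, a fixed energy is almost surely not an eigenvalue.

\section{Fredholm module and Hall conductance}

\subsection{The area cocycle and the index}

For a bounded covariant operator $A$ put
$$\cN(A)^2=\sum_{x\in X_0}\sum_{y\in X}d(x,y)\,\E|A(x,y)|^2 .$$
By \eqref{mtp}, $\cN(A^*)=\cN(A)$. Let $c(x,y,w)$ be the signed area of the
geodesic triangle with vertices $x,y,w$. Let $A^R$ be obtained from $A$ by
deleting the entries with $d(x,y)>R$.

\begin{defn*}
The {\em Hall conductance} of a covariant projection $P$ with $\cN(P)<\infty$ is
$$\sigma(P)=2i\lim_{R\to\infty}\sum_{x\in X_0}\sum_{y,w\in X}
c(x,y,w)\,\E\big[P(x,y)P^R(y,w)P^R(w,x)\big].$$
We write $\sigma_E=\sigma(P_E)$.
\end{defn*}

This is the area cocycle $\tr_{\Lambda,c}(P,P,P)$ of \cite{CHM}, with an
explicit normalisation. For $o\notin X$ let $\varphi_o(x)$ be the direction at
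$o$ of the geodesic to $x$, regarded as a complex number of modulus one. Put
$\varphi=\varphi_0$, so that $\varphi(x)=x/|x|$. The operator of the Fredholm
module is the off-diagonal matrix with entries $\varphi$ and $\bar\varphi$.

A geodesic segment at distance $r$ from $o$ subtends an angle at most $Ce^{-r}$,
while balls have volume $O(e^r)$. Hence
$\sum_\gamma|\varphi_o(\gamma x)-\varphi_o(\gamma y)|^2\le Cd(x,y)$ for
$x,y\in X$, and so, uniformly in $o$,
\begin{equation}\label{hs}
\E\,\|[\varphi_o,A]\|_{HS}^2\le C\,\cN(A)^2 .
\end{equation}
Thus $\cN(P)<\infty$ is a mean-square form of the Hilbert--Schmidt condition of
\cite{CHM}. The next proposition holds on any disorder space with an invariant
ergodic probability measure.

\begin{prop}\label{index}
If $P$ is a covariant projection with $\cN(P)<\infty$, then the limit defining
$\sigma(P)$ exists, and almost surely
$$\sigma(P)=2(g-1)\,\Index(P\bar\varphi P)\in2(g-1)\Z .$$
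\end{prop}

\begin{proof}
By \eqref{hs}, $[\varphi,P]$ is almost surely compact. Functions vanishing on
$\partial\hyp$ act compactly on $\ell^2(X)$. So, by the Stone--Weierstrass
theorem, $[f,P]$ is compact for every continuous $f$ on the closed disc. If $f$
has no zero on $\partial\hyp$, then $PfP$ is Fredholm on the range of $P$, with
an index depending only on the winding number of $f$. Consequently
$\Index(P\bar\varphi_oP)$ is independent of $o$ and invariant under $\Gamma$. It
is therefore almost surely a constant $n$.

Put $\Theta_o(A)=[\bar\varphi_o,A][\varphi_o,A]-[\varphi_o,A][\bar\varphi_o,A]$.
The formula $\Index T=\tr(1-T^*T)-\tr(1-TT^*)$ gives
\begin{equation}\label{fed}
n=\E\tr\big(P\,\Theta_o(P)\big),
\end{equation}
and \eqref{hs} gives the trace norm bound
\begin{equation}\label{theta}
\E\|\Theta_o(A)-\Theta_o(A')\|_1\le C\,\cN(A-A')\big(\cN(A)+\cN(A')\big).
\end{equation}
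So $\E\tr(P\,\Theta_o(P^R))\to n$, uniformly in $o$. Now
$$\tr\big(P\,\Theta_o(P^R)\big)=2i\sum_{x,y,w}P(x,y)P^R(y,w)P^R(w,x)
\sum_{j=1}^3\sin\alpha_j ,$$
where $\alpha_j\in(-\pi,\pi)$ are the oriented angles subtended at $o$ by the
sides of the triangle $xyw$. The function $\sin\alpha_j-\alpha_j$ of $o$ is
integrable. It is odd under reflection in the $j$th side, so its integral is
zero. The sum $\sum_j\alpha_j$ is $\pm2\pi$ inside the triangle, according to
the orientation, and zero outside. Hence
$\int_\hyp\sum_j\sin\alpha_j\,do=2\pi c(x,y,w)$.

Integrate $\E\tr(P\,\Theta_o(P^R))$ over a fundamental domain, whose area is
$4\pi(g-1)$, and unfold. For fixed $R$ everything converges absolutely. Letting
$R\to\infty$ gives $4\pi(g-1)n=2\pi\sigma(P)$.
\end{proof}

\subsection{A transport inequality}

For $\eta>0$ define
$$\Phi(z)=\sum_{x\in X_0}\E\min\{1,\im G(x,x)\}.$$

Give the space of half-planes $h\subset\hyp$ the invariant (Crofton) measure for
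which those containing exactly one of $x,y$ have measure $d(x,y)$. The bounded
measurable fields $T=(T_{\omega,h})$ of operators on $\ell^2(X)$ with
$U(\gamma)T_{\omega,h}U(\gamma)^*=T_{\gamma\omega,\gamma h}$ form a von Neumann
algebra. By \eqref{mtp},
$$\Tr T=\sum_{x\in X_0}\E\int T_{\omega,h}(x,x)\,dh$$
is a semifinite trace on it. We write $\|\cdot\|_{(p)}$ for the associated
$L^p$ norms.

Let $\chi$ be multiplication by $1_h$, and let $J=[H_0,\chi]$. Let $Q$ be the
projection onto the sites whose distance from $\partial h$ is at most the range
of $H_0$. Then $\Tr Q<\infty$, $J=QJQ$, and
\begin{equation}\label{crofton}
\cN(A)=\|[\chi,A]\|_{(2)},\qquad[\chi,G]=GJG .
\end{equation}

\begin{prop}\label{transport}
For all $z=E+i\eta$ with $\eta>0$, one has $\eta^2\cN(G(z))^2\le C\,\Phi(z)$.
\end{prop}

\begin{proof}
Put $T=\eta[\chi,G]=\eta GJG$, so that $\|T\|\le2$. Write $Q=Q_0+Q_1$, where
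$Q_1$ retains the sites with $\im G(x,x)>1$. By \eqref{ward},
$$\Tr Q_1\le C\Phi,\qquad
\eta\|GQ_0\|_{(2)}^2=\eta\|Q_0G\|_{(2)}^2\le C\Phi .$$
So $T_0=\eta GQ_0JQ_0G$ satisfies $\|T_0\|_{(1)}\le C\Phi$. The difference
$T-T_0=\eta G(Q_1J+Q_0JQ_1)G$ is a sum of two operators which factor through
$Q_1$. Its right support projection $\Pi$ therefore has $\Tr\Pi\le2\Tr Q_1$.
Since $T(1-\Pi)=T_0(1-\Pi)$, we obtain
$$\|T\|_{(2)}^2=\|T\Pi\|_{(2)}^2+\|T(1-\Pi)\|_{(2)}^2
\le4\Tr\Pi+2\|T_0\|_{(1)}\le C\Phi .\qedhere$$
\end{proof}

\begin{cor}\label{const}
Let $K\subset\R$, and suppose that $\Phi(E+i\eta)\le C\eta^\beta$ for all
$E\in K$ and $0<\eta\le1$. Then $\cN(P_E)<\infty$ for $E\in K$, and $\sigma_E$
is locally constant on $K$.
\end{cor}

\begin{proof}
Almost surely, as an improper strong integral,
$$P_E=\frac12-\frac1{2\pi}\int_0^\infty\big(G(E+i\eta)+G(E+i\eta)^*\big)\,d\eta .$$
For $E\in K$, Proposition \ref{transport} bounds $\cN(G(E+i\eta))$ by
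$C\eta^{\beta/2-1}$ when $\eta\le1$. For $\eta\ge1$, \eqref{crofton} bounds it
by $C\eta^{-2}$. Also by \eqref{crofton}, $G(E+i\eta)$ is $\cN$-continuous in
$E$. Minkowski's inequality and dominated convergence show that $\cN(P_E)$ is
finite and that $P_E$ is $\cN$-continuous on $K$. Moreover $P_{E'}\to P_E$
strongly, almost surely, as $E'\to E$. By \eqref{fed} and \eqref{theta}, the
index is continuous on $K$. Being an integer, it is locally constant.
\end{proof}

\section{The singular spectrum}

Throughout this section $L$ is fixed, $\im z>0$ and $|z|\le L$. Constants may
depend on $L$ but not on $z$.

\subsection{Comparison of the columns of the resolvent}

Call a family of nonnegative random variables $Y_{xy}(z)$ {\em tame} if
$$\E\,Y_{xy}^s\le e^{C(1+d(x,y))}$$
for some $s,C>0$ independent of $x,y,z$. Sums and products of tame families are
tame, by H\"older's inequality. The families $|V_y|$ and $|G(y,y)|$ are tame, by
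(D1) and \eqref{schur}.

\begin{lemma}\label{affine}
Let $0<4s\le\min\{s_0,1\}$. For every affine function $\ell(v)=pv+q$ with
complex coefficients and every $\zeta\in\C$,
$$\int\frac{(1+|v|)^s}{|\ell(v)|^s}\,\rho(v)\,dv\le
C\min\Big\{\frac1{|p|^s},\ \frac{(1+|\zeta|)^s}{|\ell(\zeta)|^s}\Big\}.$$
\end{lemma}

\begin{proof}
We may assume that $\ell(v)=v-v_0$, the case $p=0$ being trivial. By (D1) and
the Cauchy--Schwarz inequality, $\int(1+|v|)^{2s}|v-v_0|^{-s}\rho(v)\,dv$ is
bounded uniformly in $v_0\in\C$. This gives the first bound. The second follows
from $|\zeta-v_0|/|v-v_0|\le1+(1+|v|)(1+|\zeta|)/|v-v_0|$.
\end{proof}

\begin{lemma}\label{lower}
The family $1/|G(x,y)|$ is tame.
\end{lemma}

\begin{proof}
Let $\Lambda_0=\{x_0,\dots,x_n\}$ be a shortest path from $x$ to $y$ in the
graph. Let $\Lambda$ consist of the sites at graph distance at most one from
$\Lambda_0$, and $\Lambda'$ of those at distance exactly two. Both sets have at
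most $C(1+d(x,y))$ elements.

Allow the potential to take values in the closed lower half-plane. Then $H-z$ is
still invertible. As a function of one value $v=V_w$ we have
$G(x,y)=\ell(v)/(v-\Sigma_w)$, with $\ell$ affine and $\im\Sigma_w\ge0$. For
real $v$, $|v-\Sigma_w|\le2(1+|v|)|i+\Sigma_w|$. Lemma \ref{affine} with
$\zeta=-i$ therefore gives
$$\int|G(x,y)|^{-s}\rho(V_w)\,dV_w\le C\,|G(x,y)|^{-s}\big|_{V_w=-i}.$$
So at the cost of a factor $C^{|\Lambda'|}$ we may suppose that $V=-i$ on
$\Lambda'$.

Let $G'$ be the inverse of the restriction of $H-z$ to $X\setminus\Lambda$. If
$f$ is supported in $\Lambda'$, then
$\|1_{\Lambda'}G'f\|^2\le|\im\langle G'f,f\rangle|$. Hence
$\|1_{\Lambda'}G'1_{\Lambda'}\|\le1$. The restriction of $G$ to $\Lambda$ is
$(V_\Lambda+B)^{-1}$, where
$$B=1_\Lambda\big(H_0-z-H_01_{\Lambda'}G'1_{\Lambda'}H_0\big)1_\Lambda .$$
This matrix does not depend on $V_\Lambda$, has norm at most $C$, and agrees
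with $H_0-z$ on $\Lambda_0\times\Lambda_0$. By Hadamard's inequality,
$$|\det(V_\Lambda+B)|\le\prod_{w\in\Lambda}C(1+|V_w|).$$

The cofactor $G(x,y)\det(V_\Lambda+B)$ is affine in each $V_w$, $w\in\Lambda$.
In it, the coefficient of $\prod_{w\in\Lambda\setminus\Lambda_0}V_w$ is a corner
cofactor of the restriction of $H-z$ to $\Lambda_0$. That restriction is
tridiagonal because the path is shortest. So the coefficient has modulus
$\prod_j|H_0(x_{j-1},x_j)|\ge c^n$. Now integrate over the $V_w$ with
$w\in\Lambda\setminus\Lambda_0$ one at a time, using the first bound of Lemma
\ref{affine}, and then over the remaining variables. The result is
$\E|G(x,y)|^{-s}\le C^{|\Lambda|+|\Lambda'|}c^{-sn}$.
\end{proof}

\begin{lemma}\label{harnack}
For any nonempty $W\subset X$, the family
$\|1_WG\delta_y\|/\|1_WG\delta_x\|$ is tame.
\end{lemma}

\begin{proof}
Both norms are almost surely nonzero, by Lemma \ref{lower}. Put $v=V_y$ and
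$q=G(y,x)/G(y,y)$, which does not depend on $v$. By \eqref{schur},
$$(v-\Sigma_y)G\delta_x=(v-\Sigma_y)G^y\delta_x+qu_y,\qquad
(v-\Sigma_y)G\delta_y=u_y .$$
The function
$\ell(v)=\langle1_Wu_y,(v-\Sigma_y)G\delta_x\rangle/\|1_Wu_y\|^2$ is thus
affine, with $\ell(\Sigma_y)=q$. By the Cauchy--Schwarz inequality,
$|\ell(v)|\le\|1_WG\delta_x\|/\|1_WG\delta_y\|$. By Lemma \ref{affine} with
$\zeta=\Sigma_y$, it suffices to show that $(1+|\Sigma_y|)/|q|$ is tame. This
follows from Lemma \ref{lower}, since
$$\frac{1+|\Sigma_y|}{|q|}\le\frac{(1+|V_y|)|G(y,y)|+1}{|G(y,x)|}.\qedhere$$
\end{proof}

\subsection{Half-planes}

Define a probability measure on $X$ by
$$\nu_x(y)=\nu_x^z(y)=|G(y,x)|^2/\|G\delta_x\|^2=|u_x(y)|^2/\|u_x\|^2 .$$
It is covariant, and it does not depend on $V_x$.

\begin{prop}\label{spread}
For every half-plane $h$ and every $x\in X$ there are $C,\alpha>0$ such that
$\PP\big(\nu_x^z(h)\le\epsilon\big)\le C\epsilon^\alpha$ for all $\epsilon>0$.
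The same holds with $\bar z$ in place of $z$.
\end{prop}

\begin{proof}
Let $h^c=\hyp\setminus h$. The pairs of fixed points of elements of $\Gamma$ are
dense in $\partial\hyp\times\partial\hyp$. Taking high powers of suitable
elements, we find $\gamma_1,\gamma_2\in\Gamma$ such that $\gamma_1h^c$ and
$\gamma_2h^c$ are disjoint subsets of $h^c$. The $2^k$ words $\gamma$ of length
$k$ in $\gamma_1,\gamma_2$ then give pairwise disjoint sets $\gamma h^c$. One of
them satisfies $\E\,\nu_x(\gamma h^c)\le2^{-k}$.

For $y=\gamma^{-1}x$, covariance gives $\E\,\nu_y(h^c)\le2^{-k}$, and
$d(x,y)\le Ck$. The ratio $\nu_y(h)/\nu_x(h)$ is tame, by Lemma \ref{harnack}
with $W=h\cap X$ and with $W=X$. Hence
$$\PP\big(\nu_x(h)\le\epsilon\big)\le\PP\big(\nu_y(h)<\tfrac12\big)
+\PP\Big(\frac{\nu_y(h)}{\nu_x(h)}\ge\frac1{2\epsilon}\Big)
\le2^{1-k}+e^{C(1+k)}\epsilon^s .$$
Take $k$ to be a small multiple of $\log(1/\epsilon)$. For $\bar z$, replace
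$H_0$ by its complex conjugate.
\end{proof}

Fix half-planes $h_1,h_2,h_3$ which are seen from $0$ in pairwise disjoint
closed sectors. For $x=\gamma x_0$ with $x_0\in X_0$, and a probability measure
$\nu$ on $X$, put
$$t_x(\nu)=\nu(\gamma h_1)\,\nu(\gamma h_2)\,\nu(\gamma h_3).$$

\begin{lemma}\label{three}
There is a constant $C$ such that $\sum_{x\in X}t_x(\nu)\le C$ for every $\nu$.
\end{lemma}

\begin{proof}
It suffices to bound, for any three points $y_1,y_2,y_3$, the number of sites
$x=\gamma x_0$ with $y_j\in\gamma h_j$ for all $j$. A segment joining two of the
$h_j$ subtends an angle at $0$ which is bounded below, so it passes within
bounded distance of $0$. Each such $x$ is therefore within bounded distance of
all three sides of the triangle $y_1y_2y_3$. It follows that
$$2d(x,y_1)=d(y_1,y_2)+d(y_1,y_3)-d(y_2,y_3)+O(1).$$
Thus $x$ is within bounded distance of a specified point on the side $y_1y_2$.
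\end{proof}

\subsection{Absence of singular continuous spectrum}

Put $\mu_{yx}(I)=\langle\delta_y,1_I(H)\delta_x\rangle$. Fix $x$, and let
$\psi_E(y)=(d\mu_{yx}/d\mu_x)(E)$. For $\mu_x$-almost every $E$ we have
$\psi_E(x)=1$ and $H\psi_E=E\psi_E$ pointwise. By the Cauchy--Schwarz
inequality,
\begin{equation}\label{cs}
|\psi_E(y)|^2\,d\mu_x(E)\le d\mu_y(E).
\end{equation}
The next lemma is a form of the theorem of Jak\v si\'c and Last \cite{JL2} that
the singular spectrum is simple.

\begin{lemma}\label{simple}
Almost surely, for $\mu_x^s$-almost every $E$ and every $y$ with
$\psi_E(y)\ne0$, one has $\|\nu_x^{E+i\eta}-\nu_y^{E+i\eta}\|_{\ell^1}\to0$ as
$\eta\downarrow0$.
\end{lemma}

\begin{proof}
Let $y\ne x$, let $\mu=\mu_x+\mu_y$, and let $M(z)$ be the restriction of $G$ to
$\{x,y\}$. The matrix $\im M$ is $\eta$ times the Gram matrix of $G\delta_x$ and
$G\delta_y$. It is also, up to a constant, the Poisson integral of
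$(\mu_{ij})_{i,j\in\{x,y\}}$. By the relative Fatou theorem for Poisson
integrals, $\im M/\tr\im M$ converges at $\mu$-almost every $E$ to the density
matrix $D(E)=(d\mu_{ij}/d\mu)$.

An off-diagonal entry $\tau(z)$ of $M^{-1}$ does not depend on $V_x$ or $V_y$.
It is a linear combination of Herglotz functions, and by Lemma \ref{lower} it is
almost surely not identically zero. So the set of $E$ with $\tau(E+i\eta)\to0$
is Lebesgue null. By \eqref{avg} it is almost surely $\mu$-null.

At $\mu^s$-almost every $E$ we have $\tr\im M\to\infty$. If $\det D(E)\neq0$,
then $\|M^{-1}\|\le\|(\im M)^{-1}\|\to0$, which puts $E$ in the null set just
described. Hence $\det D=0$ almost everywhere for $\mu_x^s$. If also
$\psi_E(y)\ne0$, then all the entries of $D(E)$ are nonzero, and so
$$\frac{|\langle G\delta_x,G\delta_y\rangle|}{\|G\delta_x\|\,\|G\delta_y\|}\to1 .$$
This implies the assertion.
\end{proof}

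\begin{thm}[Large atoms theorem]\label{atoms}
For every $L$ there are $C,\alpha>0$ such that, for all $x\in X$, all Borel sets
$I\subset[-L,L]$ and all $t>0$,
$$\E\,\mu_x^s\big\{E\in I:\mu_x(\{E\})<t\big\}\le C\,t^\alpha|I| .$$
In particular, $H$ almost surely has no singular continuous spectrum.
\end{thm}

\begin{proof}
We may take $x\in X_0$. Fix $\eta\in(0,1]$. The function
$m(y,x)=\E\int_It_x(\nu_y^{E+i\eta})\,d\mu_y(E)$ is invariant under $\Gamma$. By
Lemma \ref{three} and \eqref{avg}, $\sum_xm(y,x)\le C|I|$. By \eqref{mtp} it
follows that $\sum_ym(y,x)\le C|I|$, and then \eqref{cs} gives
\begin{equation}\label{key}
\E\int_I\sum_y|\psi_E(y)|^2\,t_x(\nu_y^{E+i\eta})\,d\mu_x^s(E)\le C|I| .
\end{equation}

For a finite set $X'\subset X$, let $Z$ be the set of $E\in I$ with
$\sum_{y\in X'}|\psi_E(y)|^2>1/t$. Given $\epsilon>0$, consider two exceptional
subsets of $I$.

The first is the set where $t_x(\nu_x^{E+i\eta})\le2\epsilon$. It does not
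depend on $V_x$. By \eqref{avg} and Proposition \ref{spread}, its expected
$\mu_x$-measure is at most $C\epsilon^\alpha|I|$.

The second is the set where
$|t_x(\nu_y^{E+i\eta})-t_x(\nu_x^{E+i\eta})|>\epsilon$ for some $y\in X'$ with
$\psi_E(y)\ne0$. By Lemma \ref{simple} and dominated convergence, its expected
$\mu_x^s$-measure tends to zero with $\eta$.

On the rest of $Z$, the integrand in \eqref{key} is at least $\epsilon/t$.
Letting $\eta\downarrow0$, we find
$$\E\,\mu_x^s(Z)\le C\big(t/\epsilon+\epsilon^\alpha\big)|I| .$$
Take $\epsilon=\sqrt t$ and let $X'$ increase to $X$. This bounds the expected
$\mu^s_x$-measure of $\{E\in I:\|\psi_E\|^2>1/t\}$ by $Ct^\alpha|I|$, with a new
$\alpha$. If $\|\psi_E\|^2\le1/t$, then $\psi_E$ is an eigenvector, and
$\mu_x(\{E\})\ge\|\psi_E\|^{-2}\ge t$. This proves the inequality. The last
assertion follows on letting $t\to0$.
\end{proof}

\section{Gaps in extended states and the main theorem}

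\subsection{Intervals without absolutely continuous spectrum}

\begin{thm}[Plateau theorem]\label{plateau}
Assume {\rm(D1)}. Let $I$ be an open interval in which $H$ almost surely has no
absolutely continuous spectrum. Then the spectrum in $I$ is almost surely pure
point, $\cN(P_E)<\infty$ for every $E\in I$, and $\sigma_E$ is a constant
element of $2(g-1)\Z$ on $I$.
\end{thm}

\begin{proof}
The first assertion follows from Theorem \ref{atoms}. Let $E$ range over a
compact subset of $I$. Put $r=\eta^{1/3}$ and $t=\eta^{1/6}$, with $\eta$ so
small that $[E-r,E+r]\subset I$. Consider
$$\im G(x,x)=\int\frac{\eta\,d\mu_x(\lambda)}{(\lambda-E)^2+\eta^2}.$$
The region $|\lambda-E|>r$ contributes at most $\eta^{1/3}$. By Theorem
\ref{atoms}, the points of $[E-r,E+r]$ with $\mu_x(\{\lambda\})<t$ contribute at
most $Ct^\alpha$ in expectation. By \eqref{avg}, the probability that
$[E-r,E+r]$ contains any other point is at most $Cr/t$. Hence
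$\Phi(E+i\eta)\le C\eta^\beta$. Now apply Corollary \ref{const} and Proposition
\ref{index}.
\end{proof}

\subsection{The extended energies}

For almost every $E$, the boundary values $G(x,x;E+i0)$ almost surely exist and
are finite. By \eqref{ward} and Lemma \ref{harnack}, the ratio
$\im G(y,y)/\im G(x,x)$ is tame. By Fatou's lemma, the imaginary parts of the
boundary values are therefore either all positive or all zero. By ergodicity,
one of these alternatives has probability one. Let $\cA$ be the set of $E$ for
which it is the first. This is the non-random essential support of the
absolutely continuous spectrum, as in \cite{JL1}.

Under (D2) put $\cS=\spec(H_0)+(a,b)$. This is a finite union of open intervals,
and $\spec(H)\subset\overline\cS$. We call the finitely many points of
$\overline\cS\setminus\cS$ {\em band edges}. We need a version of Wegner's lower
bound on the density of states \cite{We,HM}.

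\begin{lemma}\label{dos}
Assume {\rm(D2)}, and let $K\subset\cS$ be compact. There is $c>0$ such that
$\sum_{x\in X_0}\E\,\mu_x(I)\ge c|I|$ for all Borel sets $I\subset K$.
\end{lemma}

\begin{proof}
It suffices to work near a point $E_0=e+v_0$, with $e\in\spec(H_0)$ and
$v_0\in(a,b)$. Choose $\delta>0$ with $[v_0-13\delta,v_0+13\delta]\subset(a,b)$,
and a finitely supported unit vector $f$ with $\|(H_0-e)f\|\le\delta$. Let
$\Lambda$ consist of the support of $f$ and its neighbours. Suppose that
$|z-E_0|<\delta$ and that $|V_w-v_0|\le\delta$ for $w\in\Lambda$.

Let $M$ be the inverse of the restriction of $G$ to $\Lambda$. Then $\im M<0$,
and $Mf=(H-z)f$ has norm at most $3\delta$. Adding a constant $t$ to the
potential on $\Lambda$ replaces $M$ by $M+t$. The measure
$dm=\pi^{-1}\im\langle f,(M+t)^{-1}f\rangle\,dt$ has total mass one, and for
$r>0$
$$\int\frac{r^2\,dm(t)}{t^2+r^2}=r\im\langle f,(M-ir)^{-1}f\rangle
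\ge1-\frac{\|Mf\|}r .$$
Taking $r=6\delta$ gives $m([-12\delta,12\delta])\ge\frac14$. Integrate this
over the admissible $V_\Lambda$, and use the lower bound for $\rho$ on
$[v_0-13\delta,v_0+13\delta]$. We obtain
$$c\le\E\im\langle f,Gf\rangle\le\sum_{x\in\Lambda}\E\im G(x,x),$$
with $c$ independent of $z$. Now let $\eta\downarrow0$.
\end{proof}

The next proposition improves the qualitative statement $\Phi\to0$ to a uniform
rate, with no assumption about neighbouring energies. The spectral gap of the
Bernoulli shift, which enters the proof, is also used in \cite{BO}.

\begin{prop}\label{uniform}
Assume {\rm(D2)}, and let $K\subset\cS$ be compact. There are $C,\beta>0$ such
that $\Phi(E+i\eta)\le C\eta^\beta$ for almost every $E\in K\setminus\cA$ and
all $0<\eta\le1$.
\end{prop}

\begin{proof}
For $t>0$ let $\Omega_x(E)$ be the event that $\|u_x(E+i\eta)\|^2\le1/t$ for all
$\eta>0$. It does not depend on $V_x$. It occurs whenever $\mu_x(\{E\})\ge t$,
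because then $\|u_x\|^2\le1/(\eta\im G(x,x))\le1/t$ by \eqref{ward}.

On a Borel set $I\subset K\setminus\cA$ the measures $\mu_x$ are almost surely
singular. Lemma \ref{dos}, Theorem \ref{atoms} and \eqref{avg} therefore give
$$c|I|\le Ct^\alpha|I|+\|\rho\|_\infty\sum_{x\in X_0}\int_I\PP(\Omega_x(E))\,dE .$$
Fix $t$ with $Ct^\alpha\le c/2$. Then there is $p>0$ such that, for almost every
$E\in K\setminus\cA$, the event $\Omega'=\bigcup_{x\in X_0}\Omega_x(E)$ has
probability at least $p$. Fix such an $E$.

Since $\Gamma$ is torsion-free and acts freely on $X$, its representation on the
functions of mean zero in $L^2(\Omega)$ is a multiple of the regular
representation. By Kesten's theorem \cite{Ke}, the Markov operator $\mathcal M$
of a simple random walk on $\Gamma$ has norm $\kappa<1$ on this space.
Chebyshev's inequality gives
$\PP(\mathcal M^k1_{\Omega'}=0)\le\kappa^{2k}/p^2$. So for $x\in X_0$, outside
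an event of this probability, $\Omega_y(E)$ occurs for some $y$ with
$d(x,y)\le C(1+k)$. For that $y$,
$$\|G\delta_x\|^2\le\frac1t\,|G(y,y)|^2\,
\frac{\|G\delta_x\|^2}{\|G\delta_y\|^2}.$$
The right side is tame by Lemma \ref{harnack}, and there are at most
$e^{C(1+k)}$ possible sites $y$. Hence
$$\PP\big(\|G\delta_x\|^2>n\big)\le\kappa^{2k}/p^2+e^{C(1+k)}n^{-s}.$$
With $k$ a small multiple of $\log n$, this is at most $Cn^{-\alpha}$. Take
$n=\eta^{-1/2}$ and use \eqref{ward}.
\end{proof}

We next show that the condition $\cN(P_E)<\infty$ fails at extended energies.
The first step of the proof is an analogue of the ballistic transport
established on trees in \cite{AW2}.

\begin{prop}\label{sharp}
For almost every $E\in\cA$ one has $\cN(P_E)=\infty$.
\end{prop}

\begin{proof}
Let $T=\eta GJG$, so that $\|T\|_{(2)}=\eta\,\cN(G)$. By \eqref{hs} and the
choice of the $h_j$, $\cN(G)^2\ge c\,\E\|1_{h_1}G1_{h_2}\|_{HS}^2$. Fix $x$. The
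mean square with respect to $V_x$ is at least the variance, so \eqref{schur} and
\eqref{ward} give
$$\|T\|_{(2)}^2\ge c\,\E\big[D(\Sigma_x)\,\nu_x^z(h_1)\,\nu_x^{\bar z}(h_2)\big],
\qquad D(\zeta)=(\im\zeta)^2\operatorname{Var}\frac1{V_x-\zeta}.$$
The function $D$ is continuous and positive on the upper half-plane. For
$E\in\cA$, $\Sigma_x(E+i\eta)$ converges almost surely to a point of that
half-plane. Proposition \ref{spread} now shows that
\begin{equation}\label{ballistic}
\liminf_{\eta\downarrow0}\|T\|_{(2)}>0\qquad(E\in\cA).
\end{equation}

Suppose that $\cN(P_E)$ is bounded on a bounded set $Z\subset\cA$ of positive
measure. By Lebesgue's density theorem there is $Z'\subset Z$ of positive
measure such that $|Z\cap(\lambda,\lambda')|\ge(\lambda'-\lambda)/2$ for all
$\lambda<\lambda'$ in $Z'$. Let $m$ be the joint spectral measure of
$J\in L^2(\Tr)$ for left and right multiplication by $H$. Since
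$[H,[P_E,\chi]]=[P_E,J]$, the integral of $(\lambda-\lambda')^{-2}dm$ over the
pairs separated by $E$ is at most $\cN(P_E)^2$. Integrating over $E\in Z$, we
see that $|\lambda-\lambda'|^{-1}$ is $m$-integrable on the off-diagonal part of
$Z'\times Z'$.

Put $\Pi=1_{Z'}(H)$. Then
$$\int_\R\|\Pi T\Pi\|_{(2)}^2\,dE=
\iint_{Z'\times Z'}\frac{2\pi\eta}{(\lambda-\lambda')^2+4\eta^2}\,dm .$$
The left side stays bounded as $\eta\downarrow0$, by Proposition
\ref{transport} and the boundedness of $Z'$. So the diagonal of $Z'\times Z'$
has no mass. Off the diagonal, the integrand is at most
$C|\lambda-\lambda'|^{-1}$ and tends to zero. Hence the integral tends to zero.

Next, using $\|T\|\le2$ and \eqref{avg},
$$\|(1-\Pi)T\|_{(2)}^2\le C\eta\,\|(1-\Pi)GQ\|_{(2)}\|QG\|_{(2)}
\le C\Big(\int_{\R\setminus Z'}\frac{\eta\,d\lambda}{|\lambda-z|^2}\Big)^{1/2}.$$
This tends to zero boundedly for almost every $E\in Z'$, and the same estimate
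holds for $T(1-\Pi)$. Hence $\int_{Z'}\|T\|_{(2)}^2\,dE\to0$. By Fatou's lemma,
this contradicts \eqref{ballistic}.
\end{proof}

\subsection{The main theorem}

Let $\cE$ be the set of points of $\cS$ which have a neighbourhood contained in
$\cA$ up to a null set. It is open and non-random. Put
$\cB=\overline\cE\setminus\cS$. This is a finite set of band edges, and it is
empty when $(a,b)=\R$.

\begin{thm}[Hyperbolic quantum Hall effect for independent disorder]\label{main}
Assume {\rm(D1)} and {\rm(D2)}.
\begin{enumerate}
\item Almost surely, the spectrum of $H$ is pure point outside the open set
$\cE$ and purely absolutely continuous in $\cE$. Every $\mu_x$ has positive
density almost everywhere in $\cE$.
\item For every $E\notin\cE\cup\cB$ one has $\cN(P_E)<\infty$, and almost surely
$$\sigma_E=2(g-1)\,\Index(P_E\bar\varphi P_E)\in2(g-1)\Z .$$
The function $\sigma_E$ is locally constant on $\R\setminus(\cE\cup\cB)$.
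\item For almost every $E\in\cE$ one has $\cN(P_E)=\infty$.
\item If $E_1<E_2$ lie outside $\cE\cup\cB$ and $\sigma_{E_1}\ne\sigma_{E_2}$,
then $(E_1,E_2)$ contains a nonempty open interval filled with purely absolutely
continuous spectrum.
\end{enumerate}
\end{thm}

\begin{proof}
Every neighbourhood of a point of $\cS\setminus\cE$ meets the complement of
$\cA$ in a set of positive measure. Also $\Phi(E+i\eta)$ is continuous in $E$.
Proposition \ref{uniform} therefore gives
\begin{equation}\label{closed}
\Phi(E+i\eta)\le C\eta^\beta\qquad(0<\eta\le1)
\end{equation}
for {\em every} $E\in\cS\setminus\cE$, with locally uniform constants. No such
$E$ lies in $\cA$. Since $\cA\subset\overline\cS$, the sets $\cA$ and $\cE$
differ by a null set. Part (3) now follows from Proposition \ref{sharp}.

Outside $\cE$ there is no absolutely continuous spectrum, so the spectrum there
is pure point by Theorem \ref{atoms}. The measure $\mu_x^s$ is carried by the
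set where $\im G(x,x)\to\infty$, and hence by the set where $\im\Sigma_x\to0$.
The latter set does not depend on $V_x$, and almost surely it meets $\cE$ in a
null set. So $\mu_x^s(\cE)=0$ by \eqref{avg}. This proves (1).

A point outside $\cE\cup\cB$ lies either in $\cS\setminus\cE$ or outside
$\overline\cE$. In the first case (2) follows from \eqref{closed}, Corollary
\ref{const} and Proposition \ref{index}. In the second it follows from Theorem
\ref{plateau}.

Finally, if $(E_1,E_2)$ does not meet $\cE$, then it does not meet $\cB$ either.
By (2), $\sigma_E$ is then constant on $[E_1,E_2]$. This proves (4).
\end{proof}

\begin{ex*}
We exhibit different plateaus for every $\Gamma$, using a lattice version of the
lowest Landau level. Fix $\theta>2$. Let $\mathcal H$ be the space of
holomorphic functions on the disc which are square integrable for the weight
$(1-|x|^2)^{\theta-2}$. If $X$ is sufficiently dense, the sampling theorem for
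Bergman spaces \cite{Se} says that
$$T:\mathcal H\to\ell^2(X),\qquad Tf(x)=(1-|x|^2)^{\theta/2}f(x),$$
is bounded above and below. Thus $-TT^*$ has spectrum in $[-C,-c_0]\cup\{0\}$
for some $c_0>0$. It commutes with the magnetic translations inherited from
$\mathcal H$. Its entries have modulus proportional to
$\cosh^{-\theta}(d(x,y)/2)$, which is summable in $y$. So it is the norm limit
of its truncations.

Let $P$ be the projection onto the range of $T$. Multiplication by $x$ preserves
this range, where it has index $-1$, and it differs from $\varphi$ by a compact
operator. Hence $\Index(P\bar\varphi P)=1$.

Take $H_0=(-TT^*)^R$ with $R$ large, and any density satisfying (D1) and (D2)
which is supported in $[-c_0/4,c_0/4]$. Along the segment from $-TT^*$ to $H$,
the energy $E=-c_0/2$ stays in a spectral gap. The Fermi projections vary
continuously in norm and commute with $\varphi$ modulo compact operators. So
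$\sigma_E=2(g-1)$, while the conductance is zero below and above the spectrum.
By Theorem \ref{main}, there is an interval of purely absolutely continuous
spectrum on each side of $E$. The upper band of $H_0$ becomes arbitrarily narrow
as $R$ grows, so the disorder may be arbitrarily large compared with its width.
\end{ex*}

\begin{rems*}
1. By part (2) and compactness, $\sigma_E$ changes value only finitely often in
any compact interval which avoids $\cB$. A finiteness statement for general
disorder appears in \cite[Theorem 4.4]{CHM}. We have not used it. Its proof
treats the positive cocycle $\psi$ of that paper as additive on orthogonal
projections, whereas $\psi_1=0$ and in general $\psi_P+\psi_{1-P}>0$.

2. Part (1) does not require a magnetic field. It shows, for example, that for
densities bounded below on $[-1,1]$, the sets of positive measure found in
\cite{BO} for the hyperbolic square lattice may be taken to be open.

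3. We have not shown that $\sigma_E$ is defined at the finitely many points of
$\cB$, or that it is constant near them. Nor have we verified the Sobolev
condition of \cite{CHM}. That condition is used there to rewrite the area
cocycle in terms of harmonic one-forms, and Proposition \ref{index} does not
need it. The continuous model is not treated here.
\end{rems*}

\end{document}
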